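# Parallel reachability in depth n^0.172, and exact shortest paths in polylogarithmic depth with almost-quadratic work

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Li [Li20] and Andoni, Stein and Zhong [ASZ20] computed approximate shortest paths in undirected graphs with near-linear work and polylogarithmic depth. The main remaining question concerns exact distances and directed graphs. It is open even for reachability.

### Previous results

Let the graph have $n$ vertices and $m$ edges, with $n\le m\le n^2$. Let $\omega$ be the matrix multiplication exponent; a recent preprint gives $\omega\le 9/4$ [OAI26].

- **Near-linear work.** Fineman [Fin18] obtained depth $\tilde O(n^{2/3})$ for reachability, and Jambulapati, Liu and Sidford [JLS19] obtained $n^{1/2+o(1)}$. The latter bound extends to exact shortest paths [CFR20, RHM+23, CF23]. The best known depth is $(n^\omega/m)^{1/(2\omega-2)}n^{o(1)}$, for reachability [ABGS26] and for shortest paths [HLMT26]. On sparse graphs this is still $n^{1/2+o(1)}$. Even $\omega=2$ would give only $(n^2/m)^{1/2}n^{o(1)}$.
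- **Polylogarithmic depth.** The best worst-case work is $\tilde O(n^\omega)$, by matrix squaring (for distances, combine [Zwi02] and [RHM+23]). This is the *transitive closure bottleneck*. Kogan and Parter [KP26] solve reachability with work $\tilde O(T^{\omega/2})$, where $T\le n^2$ is the size of the transitive closure.
- **Streaming.** With $\tilde O(n)$ space, the best bound for reachability is $n^{1/3+o(1)}$ passes [HLMT26].

### New results

Put $\gamma=3-2\sqrt2<0.1716$ and fix any $\varepsilon>0$. All algorithms below are randomized and correct with high probability. None uses fast matrix multiplication.

**Theorem 1.** In any digraph, single-source reachability, the strongly connected components and a topological order of the components can be computed with
$$O(mn^{\varepsilon})\ \text{work}\qquad\text{and}\qquad O\big((n^2/m)^{\gamma}\,n^{\varepsilon}\big)\ \text{depth}.$$
More generally, if $m=n^{2-r}$ and $0\le c\le r$, then work $O(mn^{c+\varepsilon})$ suffices for depth $O\big(n^{(\sqrt{2r}-\sqrt{r+c})^2+\varepsilon}\big)$.

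**Theorem 2.** Exact single-source shortest paths in digraphs with polynomially bounded nonnegative integer lengths can be computed with $O(n^{2+\varepsilon})$ work and polylogarithmic depth.

**Theorem 3.** The problems in Theorem 1 have streaming algorithms with $\tilde O(n)$ space and $O(n^{\gamma+\varepsilon})$ passes.

Theorem 1 breaks the square-root barrier on all digraphs. Its depth is also below what breadth-first search can achieve after adding $O(m)$ shortcut edges, where there is a lower bound of about $n^{2/9}$ [HXX25]. Theorem 2 removes the transitive closure bottleneck. On dense graphs it is an exact, directed version of Li's theorem, up to the factor $n^\varepsilon$ in work.

Two problems remain open on sparse graphs with almost-linear work: polylogarithmic depth for reachability, and depth polynomially below $\sqrt n$ for distances.

### Approach

We add no shortcuts. Suppose we know the ancestors and descendants of some random pivots. For any source set, the pivots certify some vertices as reachable and others as unreachable. The remaining vertices split into $O(\log n)$ pieces, in which the bound on the number of ancestors and descendants drops by a factor $\kappa$. The pivots' own reachability sets can be found from about $\kappa$ such queries on the two halves of the graph. As in [Pen16, Li20], recursion resolves the circularity. This gives work $n^{2+\varepsilon}$ (Sections 3 and 7).

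For sparse graphs we also construct a partition in which a query meets only a $1/k$ fraction of the graph, apart from cells that are much easier (Section 4). Querying the cells costs depth but saves work. Preprocessing them costs work but is done in parallel. Section 5 balances these effects.

## 2. Preliminaries

We use the work–depth model. Graphs are simple, and $n$ always refers to the original input. The notation $\tilde O$ hides powers of $\log n$ whose exponents may depend on $\varepsilon$.

Let $\Lambda=\lceil C\log n\rceil$ for a large constant $C$. A *sample of rate* $\pi$ contains each vertex independently with probability $\pi$. With high probability, a set $A$ that is independent of the sample contains $O(\pi|A|+\Lambda)$ sampled vertices, and contains at least one if $|A|\ge\Lambda/\pi$. We use polynomially many high-probability events. We therefore analyze the execution in which all subroutines answer correctly, counting costs up to the first failure.

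An *ordered DAG* is a DAG given with a topological order. Write $u\le v$ if $u$ reaches $v$. The sets $\mathrm{Anc}(v)$ and $\mathrm{Desc}(v)$ include $v$, and $[u,v]=\mathrm{Desc}(u)\cap\mathrm{Anc}(v)$.

- An *up-set* is closed under taking descendants, and a *down-set* under taking ancestors.
- A set $Y$ is *convex* if $[u,v]\subseteq Y$ for all $u,v\in Y$. We identify a convex set with the DAG it induces, which has the same reachability relation.
- A DAG $X$ is *$d$-bounded* if every vertex has at most $d$ ancestors and at most $d$ descendants. It then has at most $d|X|$ edges.
- A function $f$ is *monotone* if $u\le v$ implies $f(u)\le f(v)$. Its *levels* $f^{-1}(x)$ are convex. If a sum of monotone functions agrees on two comparable vertices, so does each summand.

A *query* on $X$ is a set $S\subseteq X$, and its answer is $U=\mathrm{Desc}(S)$. A vertex is *decided* once we know whether it is in $U$. A convex set $Y$ is *ready* if all its ancestors outside $Y$ are decided. For ready $Y$, let $S_Y$ consist of the vertices of $Y$ that lie in $S$ or have an in-neighbor in $U\setminus Y$. Then
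$$U\cap Y=\mathrm{Desc}(S_Y)\cap Y .$$
If $f$ is monotone on a ready set, each level becomes ready once the lower levels are decided.

## 3. Sketches and the basic recursion

Let $Z$ be $d$-bounded and let $4\Lambda^2\le\delta\le d$. A *sketch of resolution $\delta$* consists of:

- a sample $P$ of rate $4\Lambda^2/\delta$, whose members are the *pivots*;
- $\Lambda$ independent *auxiliary* samples of rate $\Lambda/\delta$;
- for each vertex, the lists of its ancestors and descendants in every sample.

The lists have length $\tilde O(d/\delta)$. They can be found by standard group testing.

**Lemma 4.** A sketch can be computed from $\tilde O(d/\delta)$ parallel queries on $Z$ and its reverse, with $\tilde O(|Z|d/\delta)$ further work and $\tilde O(1)$ further depth. The queries depend only on the samples and on fresh randomness.

*Proof.* Let $K=\tilde O(d/\delta)$ bound the number of sampled ancestors of a vertex. Hash the sampled vertices randomly into $2K$ buckets. For each bucket, bit position and bit value, query the bucket's members whose identifiers have that value in that position.

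A vertex $v$ has exactly one ancestor in a bucket if and only if, at every position, exactly one of the two queries reaches it. The answers then spell out that ancestor. Each sampled ancestor of $v$ is isolated in this way with probability at least $1/2$. Repeat $\Lambda$ times, and treat descendants symmetrically. ∎

**Lemma 5.** Suppose $Z$ has a sketch of resolution $\delta$. Let $Y\subseteq Z$ be convex and independent of the auxiliary samples. Suppose that $[u,v]\setminus\{u\}$ contains no pivot for all $u\le v$ in $Y$. Then we can compute a monotone function on $Y$ with $O(\log n)$ values whose levels are $\delta$-bounded. This takes $\tilde O(|Y|d/\delta)$ work and $\tilde O(1)$ depth.

*Proof.* With high probability, every set $[u,v]\setminus\{u\}$ of size at least $\delta/(4\Lambda)$ contains a pivot. So every interval of $Y$ has at most $\delta/(2\Lambda)$ vertices. An auxiliary sample meets an interval of this size with probability at most $1/2$. By a union bound over pairs, no such interval is met by all the auxiliary samples $R_1,\dots,R_\Lambda$.

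Put $Y_0=Y$ and
$$Y_i=\{v\in Y_{i-1}: v\text{ has an ancestor in }R_i\cap Y_{i-1}\}.$$
These are nested up-sets of $Y$. If $v\in Y_\Lambda$, there are $p_i\in R_i\cap Y$ with $p_1\le\dots\le p_\Lambda\le v$, so all auxiliary samples meet $[p_1,v]$. Hence $Y_\Lambda=\emptyset$.

Set $f_1=i$ on $Y_{i-1}\setminus Y_i$. This function is monotone. Since $R_i$ is independent of $Y_{i-1}$, every vertex of level $i$ has at most $\delta$ ancestors in $Y_{i-1}$.

The symmetric construction gives a monotone $f_2$ such that every vertex has at most $\delta$ descendants in its own level. Return $f_1+f_2$. ∎

**The pivot rule.** Consider a query on $X$. Let $Z\subseteq X$ be convex, with pivots and lists, and let $Y\subseteq Z$ be ready. The lists of $S_Y$ give the set $Q\subseteq U$ of pivots reachable from $S_Y$.

We now know the status of every pivot ancestor of $Y$. If it lies outside $Y$, it was already decided. If it lies in $Y$, it is in $U$ exactly when it is in $Q$.

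For $v\in Y$, decide $v\in U$ if $v$ has a pivot ancestor in $U$. Decide $v\notin U$ if $v$ has a pivot descendant outside $Q$. The remaining set $B$ is the intersection of $Y$ with a down-set and an up-set of $Z$, so it is ready. Moreover:

> $(*)$ Every pivot ancestor of a vertex of $B$ is outside $U$, and every pivot descendant is in $U$.

In particular, $B$ contains no pivot. Applying Lemma 5 to $B$ gives the following.

**Corollary 6.** Suppose $Y$, $S_Y$ and $U$ are independent of the sketch. Then $Y$ can be decided by $O(\log n)$ successive queries on disjoint $\delta$-bounded convex subsets. The other work is $\tilde O(|Y|d/\delta)$, plus $\tilde O(1)$ per edge incident to $Y$.

**Proposition 7.** Let $\kappa=n^{\varepsilon}$. A query on a $d$-bounded ordered DAG $X$ can be answered with $\tilde O(|X|d\kappa)$ work and $\tilde O(1)$ depth.

*Proof.* If $d<4\Lambda^2\kappa$, compute the transitive closure by repeatedly squaring the adjacency lists. This takes $\tilde O(|X|d^2)$ work.

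Otherwise, build a sketch of resolution $d/\kappa$ and apply Corollary 6. Answer the resulting queries by induction on $d$.

To build the sketch, split the topological order into two halves. Build sketches of the same resolution for both halves, independently and in parallel; single vertices are trivial. A query on $X$ or its reverse can now be answered by applying Corollary 6 to one half and then to the other. Lemma 4 obtains the sketch of $X$ from $\tilde O(\kappa)$ such queries, which are independent of the halves' sketches.

There are $O(\log n)$ halving levels. So the work per vertex $W$ and the depth $D$ satisfy
$$W(d)\le\tilde O(\kappa)\big(d+W(d/\kappa)\big),\qquad D(d)\le\tilde O(1)\,D(d/\kappa).$$
The induction has $O(1/\varepsilon)$ levels. Hence $W(d)=\tilde O(d\kappa)$ and $D(d)=\tilde O(1)$. ∎

## 4. A partition that every query mostly misses

**Lemma 8.** There is an absolute constant $C_1\ge16$ with the following property. Let $k\ge2$, and let $Z$ be $d$-bounded with $d\ge4\Lambda^2k^8$. Let $w$ be polynomially bounded positive integer vertex weights. Suppose we have independent sketches of resolutions $d/k$, $d/k^2$ and $d/k^8$.

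With $\tilde O(|Z|k^{C_1})$ work and $\tilde O(k^{C_1})$ depth, we can partition $Z$ into convex *cells*, each called *tight* or *loose*, such that:

**(a)** Tight cells are $(d/k^2)$-bounded. Loose cells are $(d/k^8)$-bounded.

**(b)** Each tight cell has a designated common ancestor $p$ and common descendant $q$ in $Z$. An up-set $U$ *crosses* the cell if $p\notin U$ and $q\in U$. For every fixed $U$, the crossed cells have expected total weight at most $w(Z)/k$.

**(c)** During a query on a DAG containing $Z$ as a convex subset, suppose $Y\subseteq Z$ is ready and $S_Y$ is given. With $\tilde O(|Y|k^8)$ work and $\tilde O(1)$ depth, we can decide all of $Y$ except a ready set $B$ that meets only loose cells and crossed cells. We also obtain a monotone function on $B$ with $\tilde O(k)$ values, such that comparable vertices in the same level lie in the same cell.

These computations read only the sketches, not the edges.

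*Proof.* Let $P_1,P_2,P_8$ be the three pivot sets.

**Step 1: pivot labels.** In the spirit of [Fin18, JLS19], define
$$\varphi(v)=|\mathrm{Anc}(v)\cap P_1|-|\mathrm{Desc}(v)\cap P_1|.$$
This function is monotone and has $\tilde O(k)$ values.

Suppose $u\le v$ and $\varphi(u)=\varphi(v)$. Then $\mathrm{Anc}(v)\setminus\mathrm{Anc}(u)$ and $\mathrm{Desc}(u)\setminus\mathrm{Desc}(v)$ avoid $P_1$, so each has at most $d/k$ vertices. Consequently, for some $K=\tilde O(k)$,
$$|P_2\cap(\mathrm{Anc}(v)\setminus\mathrm{Anc}(u))|\le K,\qquad |P_2\cap(\mathrm{Desc}(u)\setminus\mathrm{Desc}(v))|\le K.\tag{1}$$

Let $\psi(v)$ count the ancestors $p\in P_2$ of $v$ with $\varphi(p)=\varphi(v)$. This is monotone on each level of $\varphi$.

**Step 2: greedy cuts.** Maintain a monotone function $g$, initially zero. Let $A(v)$ and $D(v)$ be the ancestors and descendants of $v$ in $P_8$ that have the same $g$-value as $v$. Call $v$ *tight* if both sets are nonempty, and *loose* otherwise. Every vertex of $P_8$ is tight.

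For an up-set $U$ and a tight vertex $v$, put
$$s_v(U)=\frac{|D(v)\cap U|}{|D(v)|}-\frac{|A(v)\cap U|}{|A(v)|},\qquad s(U)=\sum_{v\text{ tight}}w(v)s_v(U).$$
If $v\in U$, then $s_v(U)$ is the fraction of $A(v)$ outside $U$. If $v\notin U$, it is the fraction of $D(v)$ inside $U$.

Replacing $g$ by $g+\mathbf 1_U$ deletes exactly this fraction of $A(v)$ or of $D(v)$. Therefore the replacement decreases
$$\Phi=\sum_{v\text{ tight}}w(v)\big(1+\ln|A(v)|+\ln|D(v)|\big)$$
by at least $s(U)$. This includes the case $s_v(U)=1$, in which $v$ becomes loose and its term disappears.

Repeatedly find an up-set whose score is within $w(Z)/(2k)$ of the maximum. If its score is at least $w(Z)/(2k)$, add its indicator to $g$; otherwise stop. Initially $\Phi=O(w(Z)\log n)$, so there are $O(k\log n)$ iterations. At the end,
$$s(U)\le w(Z)/k\quad\text{for every up-set }U.\tag{2}$$

To find these up-sets, write $s(U)=\sum_{p\in U\cap P_8}c_p$. The positive coefficients have sum $c^+\le w(Z)$. Form a bipartite graph with an edge $pq$ whenever $p\le q$ and $c_p>0>c_q$, and give vertex $p$ weight $|c_p|$.

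- An up-set $U$ gives a vertex cover of weight $c^+-s(U)$: take the positive vertices outside $U$ and the negative vertices inside it.
- Conversely, given a cover of weight $x$, the descendants of the positive vertices outside the cover form an up-set of score at least $c^+-x$.

So a $(1+1/(3k))$-approximate minimum cover suffices, with room to round the coefficients to $O(\log n)$ bits.

A covering LP with $N$ nonzeros can be $(1+\xi)$-approximated with $N\,\mathrm{poly}(\xi^{-1}\log N)$ work and $\mathrm{poly}(\xi^{-1}\log N)$ depth [LN93, You01]. Here $N=\tilde O(|Z|k^8)$. To round a fractional cover $x$, take the positive vertices with $x_p\ge\theta$ and the negative vertices with $x_q\ge1-\theta$. A uniform $\theta\in(0,1)$ loses nothing in expectation, and sorting finds the best $\theta$.

**Step 3: common ancestors and descendants.** For each rate $2^{-i}$ with $0\le i\le\lceil\log_2n\rceil$, draw $\Lambda$ independent subsamples of $P_8$. List them all as $T_1,T_2,\dots$, and put
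$$\iota(v)=\sum_j\Big(\min\{|A(v)\cap T_j|,2\}-\min\{|D(v)\cap T_j|,2\}\Big).$$
This function has $O(\log^2n)$ values and is monotone on each level of $g$.

For tight $v$, with high probability some $A(v)\cap T_j$ is a singleton. Let $p(v)$ be its element for the first such $j$. Define $q(v)$ from $D(v)$ in the same way. For loose $v$, set $p(v)=q(v)=\bot$. By symmetry, each element of $A(v)$ equals $p(v)$ with probability at most $1/|A(v)|$, and likewise for $q(v)$.

Suppose $u\le v$ agree on $g$ and $\iota$. Then $A(u)\subseteq A(v)$ and $D(v)\subseteq D(u)$, and all the truncated counts agree. The subsamples of rate $1$ show that $u$ is tight exactly when $v$ is. It follows that $p(u)=p(v)$ and $q(u)=q(v)$.

**Step 4: the cells.** Group the vertices into *blocks* by the tuple $(\varphi,g,\psi,\iota,p,q)$. The preceding monotonicity statements show that blocks are convex.

If $u\le v$ lie in one block, then $[u,v]\setminus\{u\}$ avoids $P_2$, because a pivot there would give $\psi(v)>\psi(u)$. A loose block also avoids $P_8$. Apply Lemma 5 to each tight block at resolution $d/k^2$, and to each loose block at resolution $d/k^8$. Call the resulting function $f$. The cells are the levels of $f$ within the blocks. This proves (a).

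For a fixed up-set $U$ and a tight $v$, we have $\Pr[p(v)\notin U,\ q(v)\in U]\le s_v(U)$. Together with (2), this proves (b).

**Step 5: scheduling a query.** This step plays the role of the path-splitting lemma of [JLS19]. Apply the pivot rule with pivots $P_2\cup P_8$ to obtain $B$. By $(*)$, every tight cell meeting $B$ is crossed.

Let
$$N=\{p\in P_2:\ p\le v\text{ and }\varphi(p)=\varphi(v)\text{ for some }v\in B\}.$$
By $(*)$, $N$ is disjoint from $U$, so no vertex of $B$ has a descendant in $N$. By (1), each $p\in N$ therefore has at most $K$ descendants in $N$.

In any subset of $N$, at least half the members thus have at most $2K$ ancestors in that subset. Repeatedly removing those members partitions $N$ into $O(\log n)$ sets $N_i$, such that each $p\in N_i$ has at most $2K$ ancestors in $N_i$. Define
$$t(v)=\sum_i\min\{|\mathrm{Anc}(v)\cap N_i|,\,3K\}.$$
This function is monotone and has $\tilde O(k)$ values.

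Suppose $u\le v$ in $B$ satisfy $\varphi(u)=\varphi(v)$ and $\psi(u)<\psi(v)$. Then some $p\in N_i$ with $\varphi(p)=\varphi(v)$ is an ancestor of $v$ but not of $u$. Applying (1) to $p\le v$ gives $|\mathrm{Anc}(v)\cap N_i|\le3K$. So the $i$th summand strictly increases from $u$ to $v$, and $t(u)<t(v)$.

Order $B$ lexicographically by $(\varphi+g+t,\ \iota,\ f)$. For $u\le v$, the first coordinate does not decrease. If it is equal, then $\varphi,g,\psi$ agree and $\iota$ does not decrease. If $\iota$ is also equal, then $u$ and $v$ share a block and $f$ does not decrease. If $f$ is equal too, they share a cell. This proves (c). ∎

## 5. Almost-linear work on ordered DAGs

Fix a small constant $\eta\le1/16$, and put
$$\tau=\eta^2,\qquad\sigma=\eta^3,\qquad k=n^\sigma,\qquad\Delta=\lceil m/n\rceil.$$
Give each vertex the weight $w(v)=\Delta+\deg(v)$, where the degree is taken in the input DAG. The total weight is $O(m)$.

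The procedure $\mathrm{Solve}(X,S,r,c)$ will answer a query on a $\Delta n^r$-bounded DAG $X$, using about $n^c$ work per unit of weight. Its depth exponent is governed by the function $V$ below.

### 5.1 The potential

On $[0,1]$, let $H(\mu)=\mu(1-\mu)/(1+\mu)$ for $\mu\le\sqrt2-1$, and let $H(\mu)=\gamma$ afterwards. The derivative of the fraction is $2/(1+\mu)^2-1$. Hence $H$ is differentiable, concave, nondecreasing and $1$-Lipschitz. On all of $[0,1]$,
$$H(\mu)\ge\frac{\mu(1-\mu)}{1+\mu}\qquad\text{and}\qquad H(\mu)\ge\gamma\mu\ge\mu/6.$$
Define
$$F_{r,c}(\mu)=rH(\mu)-c\mu+\eta(\mu-\mu^2/2),\qquad V(r,c)=\max_{0\le\mu\le1}F_{r,c}(\mu)\ \ge0.$$

**Lemma 9.** Let $r,c\ge0$, and let $\lambda$ maximize $F_{r,c}$. Put
$$h=\frac{\tau\lambda}{1+\lambda},\qquad a=\frac{\tau(1-\lambda)}{1+\lambda},$$
so that $2h+a=\tau$. Then:

1. $a\le c$.
2. $V(r-\tau,\,c-a)\le V(r,c)+3\eta\tau$.
3. $x+V(r-\tau-6y,\ c+x-y)\le V(r,c)+3\eta\tau$ whenever $0\le y\le x\le h+\sigma$.
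4. $V(r,c)\le(\sqrt{2r}-\sqrt{r+c})^2+\eta/2$.

*Proof.* If $\lambda=1$, then $a=0$. Otherwise $F_{r,c}'(\lambda)\le0$, so $c\ge\eta(1-\lambda)\ge a$. This proves part 1.

Strong concavity gives $F_{r,c}(\mu)\le V(r,c)-\eta(\mu-\lambda)^2/2$. So for any $2\tau$-Lipschitz function $E$ with $E(\lambda)\le0$,
$$\max_\mu\big(F_{r,c}(\mu)+E(\mu)\big)\le V(r,c)+2\tau^2/\eta=V(r,c)+2\eta\tau.$$
Note that $a\lambda=h(1-\lambda)\le\tau H(\lambda)$. For part 2, take $E(\mu)=a\mu-\tau H(\mu)$.

For part 3, the expression being maximized is
$$F_{r,c}(\mu)-\tau H(\mu)+x(1-\mu)+y\big(\mu-6H(\mu)\big).$$
This is at most $F_{r,c}(\mu)+E(\mu)+\sigma$ with $E(\mu)=h(1-\mu)-\tau H(\mu)$. Now use $\sigma=\eta\tau$.

For part 4, the function $rH(\mu)-c\mu$ attains its maximum at some $\mu\le\sqrt2-1$. With $u=1+\mu$, it equals
$$3r+c-(r+c)u-2r/u\ \le\ 3r+c-2\sqrt{2r(r+c)}.\qquad∎$$

### 5.2 The algorithm

If $r\le5\tau$, Solve uses Proposition 7 with $\kappa=n^\tau$.

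Otherwise it takes $h$ and $a$ from Lemma 9, and sets $\kappa=n^a$ and $J=\lceil h/\sigma\rceil=O(1)$. It builds a $J$-structure for $X$ with bound $d=\Delta n^r$, and uses it to answer $S$.

**Structures.** A *$0$-structure* for a DAG with bound $d$ is a sketch of resolution $d/\kappa$. For $j\ge1$, a *$j$-structure* consists of the sketches and partition of Lemma 8, together with a $(j-1)$-structure for each cell. The cell structures use fresh randomness, with bound $d/k^2$ for tight cells and $d/k^8$ for loose cells.

All resolutions exceed $4\Lambda^2$ for large $n$, because $r-8J\sigma-a\ge r-4\tau-8\sigma\ge\tau/2$.

**Querying a structure.** Start with the whole DAG as the ready set. To decide a ready set $Y$ using a structure of positive order, compute $S_Y$ and apply Lemma 8(c). Process the resulting levels in order. The intersections of the current level with the cells are all ready, so decide them in parallel using the cells' structures.

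At a $0$-structure, apply Corollary 6 and answer its queries by recursive calls to Solve. The parameters of a call depend on the order $j$ of the structure at which the query *started*:

- If $j=0$, use $(r',c')=(r-\tau,\ c-a)$.
- If $j\ge1$, let $i$ be the number of loose cells among the $j$ nested cells containing the call. Use $(r',c')=(r-\tau-6i\sigma,\ c+(j-i)\sigma)$.

**Building a structure.** We build $j$-structures for a DAG and its reverse together. A single vertex needs no structure. Otherwise:

1. Split the topological order in half. Build $j$-structures for both halves in parallel, with the same bound $d$.
2. Compute the required sketches by Lemma 4. Answer each query by querying the two halves in succession.
3. If $j\ge1$, compute the partitions, and build $(j-1)$-structures for all cells in parallel.

Step 2 uses $\tilde O(\kappa)$ parallel queries if $j=0$, and $\tilde O(k^8)$ if $j\ge1$.

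**Correctness.** Every $j$-structure in this construction lies below $J-j$ partitions. So the DAG in a recursive call has bound at most
$$\Delta n^{r-2J\sigma-6i\sigma-a}\le\Delta n^{r'},$$
taking $i=0$ when $j=0$. Also $r'\ge0$, and $c'\ge0$ by Lemma 9.

Each query is independent of the structure at which it starts. The sets presented to a cell are determined by that query, by true reachability, and by the partitions above the cell. They are therefore independent of the cell's own structure, as Corollary 6 and Lemma 8(b) require.

### 5.3 Cost

**Proposition 10.** Put $e=6\tau+C_1\sigma$. Then $\mathrm{Solve}(X,S,r,c)$ has
$$\text{expected work }\tilde O\big(w(X)\,n^{c+8\eta r+e}\big)\qquad\text{and depth }\tilde O\big(n^{V(r,c)+3\eta r+e}\big).$$

*Proof.* Each recursive call lowers $r$ by at least $\tau$. The recursion therefore has constant depth, and we may lose a polylogarithmic factor at each level. The base case has work $\tilde O(w(X)+|X|\Delta n^{6\tau})$ and depth $\tilde O(1)$.

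Since $J$ is constant, all the DAGs for which structures are built have total weight $\tilde O(w(X))$. A query on such a DAG $Z$ does $\tilde O(w(Z)(k^8+\kappa))$ work outside its recursive calls. So the total nonrecursive work is
$$\tilde O\big(w(X)(k^{C_1}+(k^8+\kappa)^2)\big)\le\tilde O(w(X)n^e).$$

The recursive calls made by one query are on disjoint sets. We bound the calls from a batch of queries that start at a $j$-structure on $Z$.

- **Case $j=0$.** The calls have total weight $\tilde O(\kappa\,w(Z))$. The factor $\kappa=n^a$ is cancelled by $c'=c-a$.
- **Case $j\ge1$.** Every tight cell containing a call is crossed by the query's answer. Apply Lemma 8(b) at each of the $j$ levels. For one query, the calls with a given $i$ have expected total weight at most $\binom ji w(Z)k^{-(j-i)}$. This cancels the increase $c'-c=(j-i)\sigma$. The batch size contributes a factor $\tilde O(k^8)=\tilde O(n^{8\eta\tau})$, which is cancelled by $r'\le r-\tau$.

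This proves the work bound.

Any chain of dependent steps contains $\tilde O(1)$ query batches and partition computations. A partition has depth $\tilde O(n^e)$. A query on a $j$-structure has $\tilde O(k^j)$ successive rounds of parallel recursive calls. By induction, its depth exponent is at most the maximum over $i$ of
$$j\sigma+V(r',c')+3\eta(r-\tau)+e.$$
For $j=0$, apply part 2 of Lemma 9. For $j\ge1$, apply part 3 with $x=j\sigma$ and $y=i\sigma$. In both cases the exponent is at most $V(r,c)+3\eta r+e$. ∎

An input with $m=n^{2-r}$ edges is $\Delta n^r$-bounded. Take $\eta$ small in terms of $\varepsilon$ and use part 4 of Lemma 9. To make the work bound worst-case, run $O(\log n)$ independent copies, and stop each at four times the expected-work bound. With high probability some copy finishes.

This proves the bounds of Theorem 1 for queries on ordered DAGs with at most $n$ vertices and $m$ edges.

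## 6. General digraphs and streaming

The next reduction iterates a directed low-diameter decomposition, following the construction of [ABC+24].

**Lemma 11.** The problems of Theorem 1 reduce to $\tilde O(1)$ queries on ordered DAGs with at most $n$ vertices and $m$ edges. The reduction uses $\tilde O(m)$ work and $\tilde O(1)$ depth.

*Proof.* Maintain a graph obtained by contracting sets of mutually reachable vertices, together with an ordering of its vertices. Let $F$ be the set of backward edges. We give a round that halves $|F|$ in expectation. After $O(\log n)$ rounds, with high probability we have the DAG of strongly connected components in topological order. One more query then solves reachability.

Give the edges of $F$ length $1$ and all other edges length $0$. Let $R=C_2\lceil\log n\rceil^2$ for a large constant $C_2$. In an induced subgraph, an in-ball or out-ball of radius at most $R$ around any set can be found by $R+1$ queries on the ordered DAG obtained by deleting $F$.

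We reorder a vertex set $X$ recursively, taking all balls inside $X$. Singletons need no work.

Using the balls of $O(\log n)$ random vertices, estimate the sizes of every vertex's radius-$R$ balls to within $0.1|X|$. Call a vertex *out-light* if its out-ball estimate is at most $0.6|X|$, and define *in-light* likewise. Any two vertices that are neither out-light nor in-light are mutually reachable, since all their balls have more than $|X|/2$ vertices.

Choose $\ell\in\{0,\dots,R-1\}$ uniformly. Order the out-light vertices randomly, and let $O_i$ be the radius-$\ell$ out-ball of the first $i$ of them. Define in-balls $I_i$ symmetrically.

- If some $|O_i|\ge0.1|X|$, take the first such $i$. Then $|O_i|\le0.8|X|$. Use the order $(X\setminus O_i,\ O_i)$ and recurse on both parts.
- Otherwise, if some $|I_i|\ge0.1|X|$, do the same with the order $(I_i,\ X\setminus I_i)$.
- Otherwise, let $O$ and $I$ be the final balls, and put $M=X\setminus(I\cup O)$. The set $M$ has no light vertex, so contract it. Use the order $(I,\ M,\ O\setminus I)$ and recurse on the two outer parts.

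The recursion has $O(\log n)$ levels. Binary search finds $i$. The sets at one level share their queries, which are made on the disjoint union of their induced subgraphs.

An edge $uv$ that points backward between parts leaves some $O_i$ or enters some $I_i$, so it belongs to $F$. If it leaves $O_i$, the distance from the first $i$ centers to $u$ is exactly $\ell$. In a random order, these prefix minima take $O(\log n)$ distinct values in expectation. In-balls are symmetric.

So an edge of $F$ becomes backward with probability $O(\log n/R)$ per level. For large $C_2$, the total probability is at most $1/2$. ∎

This completes the proof of Theorem 1.

**Proof of Theorem 3.** On an ordered DAG, run Solve with $w\equiv1$, $\Delta=1$, $r=1$ and $c=0$. It reads edges in only two places:

- It computes sets $S_Y$. One pass computes all the sets currently required, without storing edges.
- It solves base cases. One pass stores the at most $|X|n^{5\tau}$ edges of each current base case $X$.

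The proof of Proposition 10 bounds all remaining work, including the stored edges, by $O(|X|n^{\varepsilon/2})$ for small $\eta$. This also bounds the space. The number of passes is at most the depth, which is $O(n^{\gamma+\varepsilon/2})$.

Split the topological order into $O(n^{\varepsilon/2})$ intervals of at most $n^{1-\varepsilon/2}$ vertices, and process them in succession. This uses $\tilde O(n)$ space and $O(n^{\gamma+\varepsilon})$ passes.

Finally, every graph in Lemma 11 is described by the input stream and $O(n)$ stored words. That reduction therefore runs with $\tilde O(n)$ space and $\tilde O(1)$ further passes. ∎

## 7. Exact shortest paths

We use the following result of Rozhoň, Haeupler, Martinsson, Grunau and Zuzic [RHM+23].

> Exact directed single-source shortest paths with polynomially bounded nonnegative integer lengths reduce, with near-linear work and polylogarithmic depth, to $O(\log^2n)$ computations of $(1+\Theta(1/\log n))$-approximate single-source distances. These computations are on digraphs with $O(n)$ vertices and, after scaling, lengths in $\{0\}\cup[1,n^{O(1)}]$.

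Zero lengths are easily removed. On $N$ vertices, replace each length $\ell$ by $N^2\ell+1$. Report $0$ for estimates below $N^2$, and divide the others by $N^2$.

An *estimate* for a source set $S$ is a value $y(v)\in[0,\infty]$. If it is finite, it comes with a *witness* $s\in S$ such that $\mathrm{dist}(s,v)\le y(v)$. A digraph is *$(R,d)$-bounded* if its lengths lie in $[1,R]$ and all its in-balls and out-balls of radius $R$ have at most $d$ vertices. It then has at most $d$ edges per vertex.

**Proposition 12.** Let $\kappa=n^\varepsilon$, $R\le n^{O(1)}$ and $1/\mathrm{polylog}(n)\le\xi\le1$. Given an $(R,d)$-bounded digraph $X$ and a set $S$, we can compute estimates such that
$$y(v)\le(1+\xi)\,\mathrm{dist}(S,v)\qquad\text{whenever }\mathrm{dist}(S,v)\le R/2.$$
The work is $\tilde O(|X|d\kappa)$ and the depth is $\tilde O(1)$.

Theorem 2 follows by taking $d=|X|$, taking $R$ at least twice every finite distance and edge length, and decreasing $\varepsilon$.

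*Proof.* If $d<4\Lambda^2\kappa$, use repeated min-plus squaring and discard entries above $R$. This takes $\tilde O(|X|d^2)$ work.

Otherwise put $\delta=d/\kappa$ and $\zeta=\xi/(C_3\log n)$, for a large constant $C_3$. We use the proposition inductively with bound $\delta$ and accuracy $\zeta$.

A *$(T,\alpha)$-solver* is a randomized structure that works in both $X$ and its reverse. Given any $S$ independent of the structure, it returns estimates with $y(v)\le\alpha\,\mathrm{dist}(S,v)$ whenever $\mathrm{dist}(S,v)\le T$. A $(1/2,\,1+\zeta)$-solver is trivial.

We will turn a $(T,\alpha)$-solver, with $T\le R/2$ and $1+\zeta\le\alpha\le2$, into a $(2T,\ \alpha+52\zeta)$-solver. Doing so $O(\log n)$ times gives the required accuracy. Put
$$\rho=\zeta T,\qquad\theta=\rho/(4\Lambda).$$

**Relaxation.** Suppose a procedure maps source sets to estimates. To *relax* the current estimates $y$ through it with *grid* $b$, do the following for every multiple $x$ of $b$ in $[0,10T]$, in parallel. Run the procedure on $\{u:y(u)\le x\}$, add $x$ to its outputs, and pass the witnesses along. Keep the smallest estimate at each vertex.

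Estimates remain valid. Every $u$ with $y(u)\le9T$ is a source in some run with $x\le y(u)+b$, provided $b\le T$.

**Tables.** Draw fresh pivots $P$ and auxiliary samples $R_1,\dots,R_\Lambda$, at the rates for resolution $\delta$. For each sample separately, we compute a table of upper bounds $D(p,v)$ and $D(v,p)$ on the distances from and to its members $p$. These bounds are within a factor $\alpha$ whenever the distance is at most $T$. Missing entries count as $\infty$.

At most $K=\tilde O(\kappa)$ sampled vertices lie within distance $R$ of any vertex. Hash the sample into $2K$ buckets and run the old solver on each bucket. Record every estimate of at most $R$ under its witness.

Suppose $\mathrm{dist}(p,v)\le T$. With probability at least $1/2$, $p$ is the only member of its bucket within distance $R$ of $v$. The estimate is then at most $\alpha\,\mathrm{dist}(p,v)\le R$, so its witness is $p$. Repeat $\Lambda$ times, in both directions.

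**Claim.** Given these tables and a set $S$ independent of their samples, $\tilde O(1)$ recursive calls yield estimates with
$$y(v)\le\alpha\,\mathrm{dist}(S,v)+12\rho\qquad\text{whenever }\mathrm{dist}(S,v)\le T/2.$$

*Proof of the claim.* For $p\in P$, put $z(p)=\min_{s\in S}D(s,p)$. Initialize $y=0$ on $S$, and $y(v)=\min_{p\in P}(z(p)+D(p,v))$ elsewhere.

For each multiple $t$ of $\rho$ in $[0,2T]$, let $B_t$ consist of the vertices $v$ such that, for all $p\in P$,
$$D(p,v)\le2\rho\ \Rightarrow\ z(p)>t,\qquad\qquad D(v,p)\le2\rho\ \Rightarrow\ z(p)\le t.$$

*Covering $B_t$ by graphs with small balls.* For $u,v\in B_t$, the set
$$I(u,v)=\{x:\mathrm{dist}(u,x)\le\rho,\ \mathrm{dist}(x,v)\le\rho\}$$
contains no pivot. As in Lemma 5, it is therefore missed by some auxiliary sample. Put $Y_0=B_t$ and
$$Y_i=\{v\in Y_{i-1}:D(p,v)\le4\theta\text{ for some }p\in R_i\cap Y_{i-1}\},$$
$$Z_i=\{v\in Y_{i-1}:D(p,v)>\theta\text{ for all }p\in R_i\cap Y_{i-1}\}.$$
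These sets have three properties.

- $Y_\Lambda$ is empty. A vertex $v$ in it would give a sequence $p_1,\dots,p_\Lambda,v$ in $B_t$, with $p_i\in R_i$ and consecutive distances at most $4\theta$. Then all auxiliary samples would meet $I(p_1,v)$.
- Every vertex of $Z_i$ has at most $\delta$ vertices of $Y_{i-1}$ in its in-ball of radius $\theta/2$. Indeed, those vertices avoid $R_i$. The set $Y_{i-1}$ is independent of $R_i$, because the tables were computed separately.
- A path of length at most $\theta$ in $Y_{i-1}$ consists of a prefix in $Z_i$ and a suffix in $Y_i$. Its first vertex outside $Z_i$ is within distance $\theta$ from some $p\in R_i\cap Y_{i-1}$. That vertex and all later ones have $D(p,\cdot)\le4\theta$.

Define sets $Z'_j$ symmetrically, using out-balls. Call the subgraphs induced by the sets $Z_i\cap Z'_j$, with edges longer than $\theta/2$ deleted, the *small graphs*. Over all $t$, there are $\tilde O(1)$ small graphs, and each is $(\theta/2,\delta)$-bounded. Any path of length at most $\theta/4$ in $B_t$ splits into at most $2\Lambda$ subpaths, joined by single edges, each lying in a small graph.

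*Covering a shortest path.* Let $Q$ be a shortest path from $S$ to a vertex $v^*$, of length $|Q|\le T/2$. The *position* of a vertex on $Q$ is its distance from $S$.

Suppose some vertex $v$ at position $x$ has a pivot $p$ with $D(p,v)\le2\rho$ and $z(p)\le\alpha x+8\rho$. Then the initial estimate already satisfies
$$y(v^*)\le\alpha x+8\rho+\alpha(2\rho+|Q|-x)\le\alpha|Q|+12\rho.$$

Suppose there is no such vertex. If $v$ is at position $x$, every pivot with $D(v,p)\le2\rho$ has $z(p)\le\alpha x+4\rho$. Hence $v\in B_t$ for all grid values $t\in[\alpha x+4\rho,\ \alpha x+8\rho]$. A subpath of length at most $\rho$ starting at position $x$ therefore lies in $B_t$ for any grid value $t\in[\alpha x+6\rho,\ \alpha x+8\rho]$.

Cut $Q$ greedily into subpaths of length at most $\theta/4$, and split each as above. This gives at most $M=2\Lambda\lceil2T/\theta+1\rceil=\tilde O(1)$ pieces joined by single edges. Each piece lies in a small graph and has length at most $\theta/4$.

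Perform $M$ rounds. In each round, relax through the recursive algorithm on every small graph with grid $\rho/M$, and then relax every edge of $X$. Each round advances past one more piece, with stretch at most $1+\zeta\le\alpha$ and additive error at most $\rho/M$. Thus $y(v^*)\le\alpha|Q|+\rho$, which proves the claim.

**Doubling.** Build four copies of the tables from independent samples. Start with $y=0$ on $S$ and $y=\infty$ elsewhere. For each copy in turn, relax through the claim's procedure with grid $\rho$, and then relax every edge. The source sets given to each copy are independent of its samples.

A path of length at most $2T$ consists of at most four subpaths of length at most $T/2$, joined by single edges. Hence
$$y(v)\le\alpha\,\mathrm{dist}(S,v)+52\rho\qquad\text{whenever }\mathrm{dist}(S,v)\le2T.$$
For distances in $(T,2T]$, this is stretch at most $\alpha+52\zeta$. Taking the minimum with the old solver gives the new solver. The reverse direction is symmetric.

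**Cost.** A solver is a list of $O(\log n)$ of these procedures, run side by side. One use makes $\tilde O(1)$ recursive calls and does $\tilde O(|X|d)$ other work. Constructing all the tables takes $O(\log n)$ batches of $\tilde O(\kappa)$ parallel uses.

The work per vertex and the depth therefore satisfy the recurrences in Proposition 7. The induction has $O(1/\varepsilon)$ levels, so the required accuracy stays inverse polylogarithmic. The stated bounds follow. ∎
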